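# Hörmander's condition implies weak type (1,1) for operator-valued singular integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $L_2$-bounded singular integral whose kernel satisfies Hörmander's integral condition is of weak type $(1,1)$ on functions with values in any semifinite noncommutative $L_1$-space. This answers a question of Parcet. The result was previously known for convolution kernels, or under stronger regularity. Our theorem needs no size condition, allows kernels with values in the commutant, and holds on every doubling metric measure space. The main tool is a new transport inequality on trees.

## 1. Introduction

Hörmander's theorem [Hö] says that an $L_2$-bounded singular integral $T$ is of weak type $(1,1)$ if its kernel satisfies condition (H) below. Parcet [P, Remark 5.5] asked whether this remains true for functions with values in a noncommutative $L_1$-space. For matrix-valued functions the question is whether
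$$
\int \#\{\text{singular values of } Tf(x) \text{ exceeding } t\}\,dx\le \frac Ct\int \operatorname{tr}|f(x)|\,dx ,
$$
with $C$ independent of the size of the matrices.

### Previous results

- Parcet [P] proved the inequality for kernels with pointwise size and Hölder estimates. Cadilhac [C] simplified the proof and treated kernels with values in the commutant. He noted that Hörmander's condition does not suffice for his method [C, Remark 1.4].
- Cadilhac, Conde-Alonso and Parcet [CCP] weakened the regularity to an $L_2$-integral condition. Hong, Lai and Xu [HLX] treated maximal truncations under such a condition.
- Lai and Xu [LX] used a Dini-type $L_1$-condition with a supremum inside the integral.
- Hong, Wang, Wang and Xu [HWWX] answered Parcet's question for scalar **convolution** kernels on $\mathbb R^d$, including maximal versions. Their proof expands the operator in a dyadic series with a coefficient bound. They state that for general kernels they do not know how to deduce that bound from Hörmander's condition.

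### New results

Let $(X,d,\mu)$ be a metric space with a doubling Borel measure, for example $\mathbb R^d$. Let $\mathcal M\subset\widetilde{\mathcal M}$ be a unital trace-preserving inclusion of von Neumann algebras with normal semifinite faithful trace $\tau$. Put $\mathcal N=L_\infty(X)\overline\otimes\mathcal M$ and $\widetilde{\mathcal N}=L_\infty(X)\overline\otimes\widetilde{\mathcal M}$, with trace $\varphi=\int\otimes\,\tau$. Write $\lambda_t(F)=\varphi(1_{(t,\infty)}(|F|))$.

A *singular integral on $L_s$* is a bounded map $T:L_s(\mathcal N)\to L_s(\widetilde{\mathcal N})$ with two properties:

1. $T(ufu')=uT(f)u'$ for $u,u'\in\mathcal M$.
2. There is a strongly measurable kernel $K$ with values in $\mathcal M'\cap\widetilde{\mathcal M}$ such that, for bounded Borel sets $E$ and $u\in\mathcal M\cap L_1(\mathcal M)$,
$$T(1_E\otimes u)(x)=\Big(\int_EK(x,y)\,d\mu(y)\Big)u\quad\text{for a.e. }x\notin\overline E,$$
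the integral converging absolutely.

If $T_0$ is a scalar singular integral bounded on $L_2(X)$, then $T_0\otimes\mathrm{id}$ is a singular integral on $L_2$ in this sense.

**Theorem A.** *Let $1<r<\infty$ and let $T$ be a singular integral on $L_r$ of norm $A$. Suppose that*
$$
\int_{d(x,y)>2d(y,y')}\|K(x,y)-K(x,y')\|\,d\mu(x)\le H\quad\text{for a.e. }(y,y'). \tag{H}
$$
*Then for all $f\in L_1(\mathcal N)\cap L_r(\mathcal N)$,*
$$\sup_{t>0}t\,\lambda_t(Tf)\le C(A+H)\|f\|_1,$$
*where $C$ depends only on $r$ and the doubling constant.*

This answers Parcet's question in full. It is new already for scalar kernels on $\mathbb R$ and matrix algebras $\mathcal M$.

There is also a maximal version. Recall that the norm of $(F_i)$ in $L_r(\mathcal N;\ell_\infty)$ is the infimum of $\|\gamma\|_{2r}\|\gamma'\|_{2r}$ over factorizations $F_i=\gamma y_i\gamma'$ with $\|y_i\|_\infty\le1$.

**Theorem B.** *Let $\widetilde{\mathcal M}=\mathcal M$, $1\le s<\infty$ and $1<r\le\infty$. Let $(T_i)$ be countably many singular integrals on $L_s$ with scalar kernels $K_i$. Suppose that (H) holds with integrand $\sup_i|K_i(x,y)-K_i(x,y')|$, and that $\|(T_if)\|_{L_r(\mathcal N;\ell_\infty)}\le A\|f\|_r$ on $L_1\cap L_\infty$. Then for $f\in L_1\cap L_s$ and $t>0$ there is a projection $e\in\mathcal N$ with*
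$$\sup_i\|e\,T_if\,e\|_\infty\le t,\qquad t\,\varphi(1-e)\le C(A+H)\|f\|_1 .$$

Section 3 also treats maximal truncations. Section 6 shows that every Hörmander kernel has, at each finite resolution, a dyadic expansion of the kind sought in [HWWX].

### Method

We use Cuculescu's projections [Cu] and the good function of [CCP]. The known obstacle is that the off-diagonal pieces of the bad function have no summable $L_1$ bound. We do not split the bad function into pieces. We only bound its integrals over dyadic cubes, after compression by a projection that depends on the scale from which it is observed.

A purely commutative theorem, Theorem C below, converts these bounds into a sum of kernel differences. The weights in this sum do not depend on the scale of observation, which is what allows (H) to be applied.

## 2. The transport inequality

Let $\mathcal T$ be a finite forest with roots in generation $0$ and all leaves in generation $N\ge1$. We write $|Q|$ for the generation of $Q$, and $Q\subset P$ if $Q$ is $P$ or a descendant of $P$. The letter $\omega$ always denotes a leaf.

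Let numbers $a_k(\omega)>0$ be given for $0\le k<N$. For a node $Q$ and a set $I$ of integers put
$$a_k(Q)=\sum_{\omega\subset Q}a_k(\omega),\qquad a_I(Q)=\sum_{k\in I}a_k(Q),\qquad \|a\|=\sum_{k,\omega}a_k(\omega).$$

**Theorem C.** *There exist*

- *numbers $\pi(Q,\omega)\ge0$, for non-leaves $Q$ and $\omega\subset Q$, with total sum $23\|a\|$;*
- *for each node $S$, a probability measure $\nu_S$ on the leaves $\omega\subset S$;*
- *for each non-leaf $P$, a set $\mathcal F(P)$ of strict descendants of $P$ containing all leaves $\omega\subset P$;*

*with the following property. For $S\in\mathcal F(P)$, let $S'$ be its nearest strict ancestor in $\mathcal F(P)\cup\{P\}$. Let $v$ map the nodes $Q\subset P$ to a normed space, and put $z_S=\sum_\omega\nu_S(\omega)v(\omega)$. Then*
$$
\sum_{S\in\mathcal F(P)}a_{[|P|,|S|)}(S)\,\|z_S-z_{S'}\|\le C_0\sum_{\omega\subset Q\subset P}\pi(Q,\omega)\,\|v(Q)-v(\omega)\|, \tag{1}
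$$
*where $C_0=2\cdot10^6$.*

The point is that one plan $\pi$ serves every $P$, with a constant independent of $N$. The proof occupies Sections 4 and 5. For a leaf $P$ we put $\mathcal F(P)=\emptyset$.

## 3. Proofs of Theorems A and B

### 3.1. Dyadic cubes and the kernel

We use the dyadic cubes of [Ch] and [HK, Theorem 2.2]. There are $0<\delta<1$, constants $c_1,C_1>0$, and nested Borel partitions $\mathcal D_k$ of $X$, $k\in\mathbb Z$, such that each $Q\in\mathcal D_k$ satisfies
$$B(x_Q,c_1\delta^k)\subset Q\subset B(x_Q,C_1\delta^k)$$
for some point $x_Q$. Cubes of different generations are regarded as distinct.

Let $\widehat Q$ be the parent of $Q\in\mathcal D_k$, and let $Q^*=\{x:d(x,Q)\le4C_1\delta^k\}$. Then $Q^*\subset\widehat Q^*$. By doubling, $\mu(\widehat Q^*)\le\kappa\mu(Q)$ for a constant $\kappa$. In particular each cube has finitely many children.

Write $f_Q$ for the average of $f$ over $Q$, and $K_Q(x)$ for that of $K(x,\cdot)$. Averaging (H) gives
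$$\int_{X\setminus Q^*}\|K_Q(x)-K_S(x)\|\,d\mu(x)\le H\qquad(S\subset Q). \tag{2}$$

Let $\mathcal T$ consist of finitely many cubes of one generation, renumbered as generation $0$, and all their descendants down to generation $N$. For $x\in X$ let $\mathcal W(x)$ be the set of maximal $P\in\mathcal T$ with $x\notin P^*$. A cube $Q\in\mathcal T$ satisfies $x\notin Q^*$ exactly when it lies in some $P\in\mathcal W(x)$, and that $P$ is unique.

Given weights $a$, apply Theorem C and put $z_S(x)=\sum_\omega\nu_S(\omega)K_\omega(x)$.

**Lemma 1.**
$$\int_X\sum_{P\in\mathcal W(x)}\sum_{S\in\mathcal F(P)}a_{[|P|,|S|)}(S)\,\|z_S(x)-z_{S'}(x)\|\,d\mu(x)\le23\,C_0H\|a\|.$$

*Proof.* Apply (1) with $v(Q)=K_Q(x)-K_P(x)$. The integrand is at most
$$C_0\sum_{Q:\,x\notin Q^*}\ \sum_{\omega\subset Q}\pi(Q,\omega)\|K_Q(x)-K_\omega(x)\|.$$
Integrate and use (2). ∎

### 3.2. The decomposition

A *step function* is a finite sum of terms $1_Q\otimes u$ with $Q$ dyadic and $u\in\mathcal M\cap L_1(\mathcal M)$. Fix a nonzero step function $f\ge0$ and $t>0$. Choose $\mathcal T$ so that $f$ vanishes outside its roots and is constant on its leaves.

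If $X$ is bounded, we take $X$ as the only root. Otherwise $\mu(X)=\infty$, and we take the roots so large that $f_Q\le t$ on each of them.

Define Cuculescu's projections by
$$p_Q=1_{(t,\infty)}(q_{\widehat Q}f_Qq_{\widehat Q}),\qquad q_Q=q_{\widehat Q}-p_Q,$$
with $q_{\widehat Q}=1$ when $Q$ is a root. Then
$$q_{\widehat Q}f_Qq_{\widehat Q}=q_Qf_Qq_Q+p_Qf_Qp_Q,\qquad q_Qf_Qq_Q\le t,\qquad tp_Q\le p_Qf_Qp_Q. \tag{3}$$
The $p_Q$ along a branch are orthogonal, so
$$\sum_Q\mu(Q)\tau(p_Qf_Q)=\sum_Q\int_Q\tau(p_Qf)\,d\mu\le\|f\|_1. \tag{4}$$

Put
$$g=\sum_\omega1_\omega\, q_\omega f_\omega q_\omega+\sum_{|Q|\ge1}1_Q\,p_Qf_Qp_Q,\qquad b=f-g.$$
Induction from the leaves, using (3), gives
$$g_S=q_Sf_Sq_S+\sum_{Q\supset S,\ |Q|\ge1}p_Qf_Qp_Q. \tag{5}$$
For $|Q|\ge1$ we have $f_Q\le\kappa f_{\widehat Q}$, hence $p_Qf_Qp_Q\le\kappa tp_Q$. Together with (5) at the roots, this gives
$$0\le g\le\kappa t,\qquad\|g\|_1\le\|f\|_1. \tag{6}$$

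For $S\subset P$ define the self-adjoint element
$$M_P(S)=\int_Sq_P\,b\,q_P\,d\mu .$$

**Lemma 2.** *We have $M_P(P)=0$. There are weights $a_k(\omega)>0$ with $\|a\|\le5\|f\|_1$ such that $\|M_P(S)\|_1\le a_{[|P|,|S|)}(S)$ whenever $S\subset P$.*

*Proof.* Let $e=q_P-q_S=\sum_{S\subset Q\subsetneq P}p_Q$. By (5),
$$\mu(S)^{-1}M_P(S)=ef_Se+ef_Sq_S+q_Sf_Se-\sum_{S\subset Q\subsetneq P}p_Qf_Qp_Q .$$
This vanishes if $S=P$. As in [P, C], we use $\|f_S^{1/2}q_Sf_S^{1/2}\|_\infty=\|q_Sf_Sq_S\|_\infty\le t$. It gives
$$2\|ef_Sq_S\|_1\le2\|e\|_2\|ef_Sq_S\|_2\le2\big(t\,\tau(e)\,\tau(ef_S)\big)^{1/2}\le t\tau(e)+\tau(ef_S).$$
By the last inequality in (3), it follows that
$$\|M_P(S)\|_1\le2\mu(S)\sum_{S\subset Q\subsetneq P}\tau\big(p_Q(f_S+f_Q)\big).$$
Take $a_k(\omega)=2\mu(\omega)\tau(p_Q(f_\omega+f_Q))+\varepsilon$, where $Q\supset\omega$ has generation $k+1$. By (4), $\|a\|\le5\|f\|_1$ for small $\varepsilon>0$. ∎

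Define
$$\zeta(x)=1-\bigvee\{p_Q:Q\in\mathcal T,\ x\in\widehat Q^*\}.$$
By (3) and (4),
$$\varphi(1-\zeta)\le\kappa\|f\|_1/t. \tag{7}$$
If $x\in\widehat P^*$, then $\zeta(x)\le q_P$. Hence $\zeta(x)\le q_\omega$ for $x\in\omega^*$, and $\zeta(x)\le q_P$ for every $P\in\mathcal W(x)$. For the latter, note that a root can belong to $\mathcal W(x)$ only if $X$ is unbounded, and then $q_P=1$.

**Lemma 3.** *Use the weights of Lemma 2. For almost every $x$,*
$$\zeta(x)\,Tb(x)\,\zeta(x)=\zeta(x)\Big(\sum_{P\in\mathcal W(x)}\sum_{S\in\mathcal F(P)}\big(z_S(x)-z_{S'}(x)\big)M_P(S)\Big)\zeta(x). \tag{8}$$
*Consequently $\|\zeta\,Tb\,\zeta\|_1\le115\,C_0H\|f\|_1$.*

*Proof.* Write $b=\sum_\omega1_\omega b_\omega$. A leaf with $x\in\omega^*$ contributes nothing, because $M_\omega(\omega)=0$ gives
$$q_\omega T(1_\omega b_\omega)q_\omega=T(1_\omega q_\omega b_\omega q_\omega)=0.$$
Every other leaf lies in a unique $P\in\mathcal W(x)$. Since $K_\omega(x)$ commutes with $q_P$, it contributes $\zeta(x)K_\omega(x)M_P(\omega)\zeta(x)$.

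Now
$$K_\omega(x)=z_P(x)+\sum_{S\in\mathcal F(P),\,S\supset\omega}\big(z_S(x)-z_{S'}(x)\big).$$
Multiply by $M_P(\omega)$ and sum over $\omega\subset P$. Since $M_P$ is additive and $M_P(P)=0$, this gives (8). The norm bound follows from Lemmas 1 and 2. ∎

### 3.3. Conclusion

*Proof of Theorem A.* Normalize $A+H=1$. For a positive step function $f$ write
$$Tf=Tg+\zeta\,Tb\,\zeta+(1-\zeta)Tb+\zeta\,Tb\,(1-\zeta).$$
The last two terms each have support of trace at most $\varphi(1-\zeta)$. We use the standard inequality $\lambda_{s+t}(F+G)\le\lambda_s(F)+\lambda_t(G)$; see [FK]. Together with (6), (7) and Lemma 3, it gives
$$\lambda_{2t}(Tf)\le\frac{\|g\|_r^r}{t^r}+\frac{\|\zeta\,Tb\,\zeta\|_1}t+2\varphi(1-\zeta)\le\big(\kappa^{r-1}+115\,C_0+2\kappa\big)\frac{\|f\|_1}t .$$
A general step function is a combination of four positive ones. Finally, if step functions $f_n$ tend to $f$ in $L_1\cap L_r$, then
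$$\lambda_{2t}(Tf)\le\lambda_t(Tf_n)+t^{-r}\|f-f_n\|_r^r,$$
and we let $n\to\infty$. ∎

*Proof of Theorem B.* Normalize $A+H=1$ and let $f$ be a positive step function. Lemma 1 holds with the $\ell_\infty$-norm over $i$, and (8) holds for each $T_i$. Put
$$h(x)=\sum_{P\in\mathcal W(x)}\sum_{S\in\mathcal F(P)}\|z_S(x)-z_{S'}(x)\|_{\ell_\infty}\,|M_P(S)|.$$
Then $\|h\|_1\le115\,C_0\|f\|_1$. For each $i$, the real and imaginary parts of the bracket in (8) lie between $-h$ and $h$. So $e_1=\zeta\wedge1_{[0,t]}(h)$ satisfies $\|e_1\,T_ib\,e_1\|_\infty\le2t$.

If $r=\infty$, then $\|T_ig\|_\infty\le\kappa t$, and we put $e_2=1$. Otherwise write $T_ig=\gamma y_i\gamma'$ with $\|y_i\|_\infty\le1$ and $\|\gamma\|_{2r}^2=\|\gamma'\|_{2r}^2\le2\|g\|_r$. Put
$$e_2=1_{[0,t]}(\gamma\gamma^*)\wedge1_{[0,t]}(\gamma'^*\gamma'),$$
so that $\|e_2\,T_ig\,e_2\|_\infty\le t$. By (6), (7) and Chebyshev's inequality, $\varphi(1-e_1\wedge e_2)\le C\|f\|_1/t$. Rescaling $t$ and using linearity proves the theorem for step functions.

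For general $f$, write $f=\sum_{n\ge1}f_n$ in $L_s$, with step functions satisfying $\|f_n\|_1\le8\cdot4^{-n}\|f\|_1$. Apply the result to $f_n$ at height $2^{-n}t$ and intersect the projections. ∎

**Corollary.** *Let $K$ be a scalar kernel on $\mathbb R^d$ satisfying (H) and $|K(x,y)|\le A|x-y|^{-d}$. Put $T_\varepsilon f(x)=\int_{|x-y|>\varepsilon}K(x,y)f(y)\,dy$. If $\|(T_\varepsilon f)_{\varepsilon>0}\|_{L_r(\mathcal N;\ell_\infty)}\le A\|f\|_r$ for some $1<r<\infty$, then the conclusion of Theorem B holds for $(T_\varepsilon)_{\varepsilon>0}$ on $L_1\cap L_r$.*

*Proof.* The averages $U_i=\int_1^2T_{2^i\varepsilon}\,d\varepsilon$, $i\in\mathbb Z$, inherit the maximal $L_r$ bound. For $|x-y|>2|y-y'|$ their kernels satisfy
$$\sup_i|K_i(x,y)-K_i(x,y')|\le|K(x,y)-K(x,y')|+\frac{4A|y-y'|}{|x-y|^{d+1}}.$$
So Theorem B applies to $(U_i)$.

Let $f\ge0$ and $2^i\le\varepsilon<2^{i+1}$. The real and imaginary parts of $(T_\varepsilon-U_i)f(x)$ lie between $\pm C_dA$ times the average of $f$ over $B(x,2^{i+1})$. The family of ball averages satisfies the maximal weak $(1,1)$ inequality, by Mei's theorem [M]; see also [HLW]. ∎

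## 4. Construction of the transport plan

It suffices to prove Theorem C for a single tree. We describe a flow of mass from the root towards the leaves through finitely many *containers*. Mass is created at the non-leaf nodes. The content of each container is divided among later containers in specified proportions, and all mass comes to rest at the leaves. The scheme resembles the merging rules for dynamic data structures in [BS].

A *particle* is a complete trajectory of this flow. Its mass is the mass created at its birth node times the product of the proportions along it. This defines a finite measure $\mathbb P$ on the finite set of particles. It has the **Markov property**: among the particles passing through a given container, past and future are independent.

### The state

When the flow leaves a non-leaf node $Q$, the set $\{0,\dots,|Q|\}$ is partitioned into intervals called *blocks*, ordered from left to right. Each block $B$ has three containers, whose masses satisfy
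$$\text{reserve}=a_B(Q),\qquad\text{inbox}\le7a_B(Q),\qquad\text{store}\le14a_B(Q). \tag{9}$$
Particles in the reserve or inbox of $B$ have *position* $\max B$. Those in its store have position $\min B-1$. There is one more container, the *dump*, with position $-1$.

Each container of $B$ sends the fraction $a_B(Q_1)/a_B(Q)$ of its content to the corresponding container at each child $Q_1$. The dump is divided equally among the children. Thus (9) holds on arrival at every node.

### The event at a node

At a non-leaf node $Q$ of generation $n$, the following four steps are performed. At the root we start with no blocks and no mass.

**1. Birth.** Add a temporary block $\{n\}$, holding new mass $23a_n(Q)$ at position $n$.

**2. Range.** Let $G(k)$ be the mass at $Q$ in positions $\ge k$, and let $W(k)=a_{[k,n]}(Q)$. Call a block $B$ *ripe* if
$$G(\min B)\ge8W(\min B).$$
The block $\{n\}$ is ripe. The *range* of $Q$ is the union $[j,n]$ of the longest run of consecutive ripe blocks ending with $\{n\}$. Put $w_Q=W(j)$.

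The *participants* are all particles in the containers of these blocks. Their total mass $\sigma_Q$ is at least $8w_Q$. Every position is $-1$ or the maximum of a block, so $G$ is constant on each block. Hence $G(k)\ge8W(k)$ for all $k\in[j,n]$.

**3. New blocks.** Let $l$ be the largest $k\in[j,n]$ with $W(k)\ge w_Q/2$. Replace the blocks in the range by $[j,l]$, called the *base* of $Q$, and the singletons $\{l+1\},\dots,\{n\}$. Then
$$a_{[j,l]}(Q)\ge w_Q/2. \tag{10}$$
Fill the reserves of the new blocks from right to left. For a new block $B$, use participants of position $\ge\max B$, and in total use at most half of each container. This is possible because the cumulative demand through $B$ is
$$W(\min B)\le2W(\max B)\le G(\max B)/4 .$$

**4. Pool.** Put all remaining participants in a single container, the *pool* of $Q$. Its mass is $\sigma_Q-w_Q\ge7w_Q$. Send mass $7w_Q$ from the pool to the store of the base. The rest is the *export*, of mass $e_Q=\sigma_Q-8w_Q$. Send it to the inbox of the block $B^-$ immediately to the left of the range, or to the dump if $j=0$. All other inboxes and stores of new blocks are empty.

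### Properties

The bounds (9) are preserved. For the new store this follows from (10). For the inbox of $B^-$, let $i$ be its previous mass. Since $B^-$ is not ripe,
$$\sigma_Q+a_{B^-}(Q)+i=G(\min B^-)<8w_Q+8a_{B^-}(Q).$$
Therefore $i+e_Q<7a_{B^-}(Q)$.

We record three facts that follow directly from the rules.

- **(a)** Positions never increase along a trajectory.
- **(b)** Given its past, a participant enters the pool with probability at least $1/2$. It leaves the pool with position $j-1$.
- **(c)** Just after the event at $Q$, the particles of position $\ge j$ are exactly those in the new reserves. Their mass is $w_Q$.

Define $\pi(Q,\omega)$ as the mass of the particles born at $Q$ that end at $\omega$. Its total is $23\sum_Qa_{|Q|}(Q)=23\|a\|$.

For a non-leaf $S$, let $\nu_S$ be the law of the final leaf of a particle in the pool of $S$. Put $\nu_\omega=\delta_\omega$.

Finally, let $\mathcal F(P)$ consist of the leaves $\omega\subset P$ and the non-leaves $S\subsetneq P$ whose range contains $|P|$.

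## 5. Proof of the transport inequality

Fix $P$ and $v$, and put $m=|P|$. The range of $P$ itself contains $m$. For a particle born at some $Q\subset P$, let $v_0=v(Q)$, and let $v_\infty$ be the value of $v$ at its final leaf. The sum on the right of (1) is $\int\|v_0-v_\infty\|\,d\mathbb P$, taken over these particles.

### 5.1. Reduction to an inequality for sets

For $S\in\mathcal F(P)\cup\{P\}$, let $V_S$ be the set of particles that are born at $S$ or arrive at $S$ with position $\ge m$. By (a), they were all born at nodes $Q\subset P$. Put
$$\beta_S=\int_{V_S}\|v_0-z_S\|\,d\mathbb P .$$

**Lemma 4.** $\sum_S\beta_S\le2\int\|v_0-v_\infty\|\,d\mathbb P$.

*Proof.* If $S$ is not a leaf, all particles of $V_S$ are participants at $S$. Let $V_S^\circ$ consist of those that enter the pool. By (b), the Markov property and Jensen's inequality,
$$\beta_S\le2\int_{V_S^\circ}\|v_0-z_S\|\,d\mathbb P\le2\int_{V_S^\circ}\|v_0-v_\infty\|\,d\mathbb P .$$
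If $S$ is a leaf, the same bound holds with $V_S^\circ=V_S$. The sets $V_S^\circ$ are disjoint, since a particle leaving one of these pools has position $<m$ from then on. ∎

Fix a non-leaf $R\in\mathcal F(P)\cup\{P\}$. Call the nodes $S\in\mathcal F(P)$ with $S'=R$ the *ends*. Call the nodes strictly between $R$ and an end *inner*. A *station* is an inner node or an end.

A particle is *initial* if it is at $R$ with position $\ge m$ just after the event there. Let $\mathcal P$ consist of the initial particles and the particles born at inner nodes.

At an inner node the range $[j,n]$ has $j>m$. So all its participants have position $\ge m$ both before and after the event, and they belong to $\mathcal P$. It follows that $\mathcal P$ is the disjoint union, over the ends $S$, of the sets
$$\mathcal P_S=\{\text{particles arriving at }S\text{ with position}\ge m\}.$$
The set $\mathcal P_S$ contains the reserves of all blocks meeting $[m,|S|)$. Hence
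$$\mathbb P(\mathcal P_S)\ge a_{[m,|S|)}(S). \tag{11}$$

**Lemma 5.** *Let $\xi,\eta:\mathcal P\to\{0,1\}$. Suppose that $\xi$ depends only on the birth node and vanishes on initial particles, and that $\eta$ is constant on each $\mathcal P_S$. Put $\Delta=\mathbb P(\xi\ne\eta)$. Then*
$$\mathbb P(\eta=1)\le4\cdot10^5\,\Delta .$$

*Proof of Theorem C, given Lemma 5.* On $\mathcal P$ define $u=0$ for initial particles and $u=\|v_0-z_R\|$ for the others. Define $U=\|z_S-z_R\|$ on $\mathcal P_S$. Initial particles lie in $V_R$, and $\mathcal P_S\subset V_S$. So
$$\int_{\mathcal P}|u-U|\,d\mathbb P\le\beta_R+\sum_{S'=R}\beta_S .$$
Apply Lemma 5 to $\xi=1_{u>s}$ and $\eta=1_{U>s}$, and integrate over $s>0$. With (11), this gives
$$\sum_{S'=R}a_{[m,|S|)}(S)\|z_S-z_R\|\le\int_{\mathcal P}U\,d\mathbb P\le4\cdot10^5\Big(\beta_R+\sum_{S'=R}\beta_S\Big).$$
Sum over $R$. Each $\beta_S$ occurs at most twice, so Lemma 4 gives (1). ∎

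### 5.2. Proof of Lemma 5

A birth adds mass $23a_n(Q)$, but by (9) it adds only $22a_n(Q)$ to the total capacity of the containers. So a group of blocks that exports nothing can absorb only a limited amount of new mass. We apply this in Step 4 to the blocks influenced by particles with $\xi=1$. Steps 1–3 bound the ways in which those blocks can gain free capacity.

#### Step 1. Two quantities controlled by $\Delta$

For an inner node $Q$, let $\mathcal P_Q$ be its set of participants, and let $L_Q\subset\mathcal P_Q$ be the set of particles entering its pool. For an end $S$, put $L_S=\mathcal P_S$. For each station $Q$, let $\theta_Q$ be the mean of $\xi$ over $L_Q$.

Give each particle of $\mathcal P$ a *colour*. It starts as $\xi$ and is reset to $\theta_Q$ whenever the particle enters $L_Q$. On $\mathcal P_Q$, let $\chi_Q$ be the colour just before the possible reset at $Q$.

The mean of $\chi_Q$ over $L_Q$ is $\theta_Q$. To see this, split $L_Q$ according to the last inner pool $L_{Q_1}$ visited earlier, if there is one. By the Markov property, the mean of $\xi$ on that part is $\theta_{Q_1}$, which is its colour. On the remaining part the colour is $\xi$ itself.

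Consequently the reset at $Q$ lowers the integral of the squared colour by $\int_{L_Q}(\chi_Q-\theta_Q)^2\,d\mathbb P$. Summing over stations,
$$\sum_Q\int_{L_Q}(\chi_Q-\theta_Q)^2\,d\mathbb P=\sum_{S\text{ end}}\mathbb P(\mathcal P_S)\,\theta_S(1-\theta_S)\le\Delta .$$
The last inequality holds because $\eta$ is constant on $\mathcal P_S$.

Let $J_Q$ be the mass of the particles in $\mathcal P_Q$ with $|\chi_Q-\theta_Q|\ge1/8$. By (b) and Chebyshev's inequality,
$$\sum_QJ_Q\le128\Delta. \tag{12}$$

Call a station *mixed* if $1/8\le\theta_Q\le7/8$. Let $Z$ be the union of the sets $L_Q$ over mixed stations. Then
$$\mathbb P(Z)\le8\Delta. \tag{13}$$
Indeed, split $Z$ according to the last mixed station $Q$ whose set $L_Q$ the particle enters. If $Q$ is inner, then within $L_Q$ both this condition and $\eta$ depend only on the future, while $\xi$ depends only on the past. So $\xi\ne\eta$ on at least $1/8$ of this part. If $Q$ is an end, the part is all of $\mathcal P_Q$, and the same conclusion holds.

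#### Terminology for the remaining steps

From now on we consider only blocks that meet $[m,\infty)$, and we ignore the temporary blocks. Each such block was created at $R$ or at an inner node.

A block *expires* at the first later station, along each branch, that is an end or whose range contains the block. If $B$ is created at $Q$, every branch through $Q$ contains exactly one station where $B$ expires. Hence
$$a_B(Q)=\sum_{E:\ B\text{ expires at }E}a_B(E). \tag{14}$$
Particles stay in the containers of $B$, with unchanged colour, until $B$ expires. At the expiry station $E$, the reserve and inbox of $B$ lie in $\mathcal P_E$. So does its store, if $B$ was created at an inner node. When a block expires, all blocks to its right expire too.

An inner node $Q$ is *hot* if $\theta_Q\ge1/4$. At any moment, the *zone* consists of the leftmost surviving base of a hot node and all blocks to its right. It is empty if there is no such base.

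A hot node $Q$ is *leading* if no base of an earlier hot node survives the event at $Q$. Just after such an event, the zone consists of the blocks created at $Q$. At any moment at most one base of a leading node survives.

A block is *cold* if it was created at $R$ or at an inner node that is not hot. **Every block outside the zone is cold.** Indeed, a block created at a hot node is that node's base or lies to its right, and the base survives at least as long as the block does.

#### Step 2. Leading nodes with $\theta_Q\le3/4$

We claim that
$$\sum_{Q\text{ leading},\ \theta_Q\le3/4}w_Q\le552\Delta. \tag{15}$$

Let $Q$ be such a node and let $B$ be its base. Let $Y_Q$ be the set of particles born at those inner nodes where $B$ is present on arrival. The sets $Y_Q$ are disjoint for distinct leading nodes.

Suppose that $B$ expires at $E$. Its store there has mass at least $7a_B(E)$ and colour $\theta_Q\in[1/4,3/4]$. There are three cases.

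1. *$E$ is not mixed.* The store is counted in $J_E$, so $a_B(E)\le J_E$.
2. *$E$ is a mixed end.* Then $a_B(E)\le\mathbb P(\mathcal P_E)$, and $\mathcal P_E\subset Z$.
3. *$E$ is a mixed inner node.* Then $B$ is ripe at $E$, so the participants of position $\ge\min B$ have mass at least $8a_B(E)$. By (b), at least half of this mass enters $L_E\subset Z$.

By (a) and (c), each particle counted in case 3 either belongs to $Y_Q$ or was in a reserve filled at $Q$. Different expiry stations involve disjoint sets of particles. Using (10), we get
$$4\sum_{\text{case 3}}a_B(E)\le w_Q+\mathbb P(Z\cap Y_Q)\le2a_B(Q)+\mathbb P(Z\cap Y_Q).$$
Insert this in (14) and absorb the term $a_B(Q)/2$:
$$a_B(Q)\le2\sum_{\text{case 1}}J_E+2\sum_{\text{case 2}}\mathbb P(\mathcal P_E)+\tfrac12\mathbb P(Z\cap Y_Q).$$
At most one leading base expires at each station. By (12) and (13), the sum of the right side over $Q$ is at most $(256+16+4)\Delta$. Since $w_Q\le2a_B(Q)$, this proves (15).

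#### Step 3. Leading nodes with $\theta_Q>3/4$

For a station $E$, let $n_E$ be the sum of $a_B(E)$ over the cold blocks $B$ expiring at $E$. We claim that
$$\sum_{E:\ \theta_E>5/8}n_E\le256\Delta. \tag{16}$$

The number $n_E$ is the mass in the reserves of these blocks. Consider a particle in one of these reserves, with $\theta_E>5/8$.

- If its colour is at most $1/2$, it is counted in $J_E$.
- If its colour exceeds $1/2$, the block was not created at $R$, where all colours are $0$. So it was created at an inner node $Q$ with $\theta_Q<1/4$, and the particle is counted in $J_Q$.

Each pair (particle, station) is used at most once in each of these two ways. Thus (12) gives (16).

Next we claim that
$$\sum_{Q\text{ leading},\ \theta_Q>3/4}e_Q\le1920\Delta. \tag{17}$$

The export of such a node enters the inbox of a block $B^-$ that meets $[m,\infty)$ and lies outside the zone. So $B^-$ is cold. Follow the exported particles until $B^-$ expires at a station $E$. Their colour still exceeds $3/4$.

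If $\theta_E\le5/8$, they are counted in $J_E$. If $\theta_E>5/8$, we use (9): the inboxes of all cold blocks expiring at $E$ have total mass at most $7n_E$. Each pair (particle, $E$) arises from at most one export, namely the one from the last pool the particle visited. So the sum in (17) is at most $(128+7\cdot256)\Delta=1920\Delta$.

#### Step 4. The free capacity of the zone

At a node $Q$ define
$$\Phi=\sum_{B\text{ in the zone}}\big(22a_B(Q)-\text{mass in the containers of }B\big).$$
Let $\Phi^-(Q)$ be its value on arrival and $\Phi^+(Q)$ its value after the event. Both are nonnegative by (9).

We have $\Phi^+(R)=0$. For $Q=R$ and for inner $Q$, the value $\Phi^+(Q)$ is the sum of $\Phi^-$ over the children of $Q$. Hence
$$\sum_{Q\text{ inner}}\big(\Phi^+(Q)-\Phi^-(Q)\big)=\sum_{S\text{ end}}\Phi^-(S)\ge0. \tag{18}$$

Put $\alpha_Q=a_{|Q|}(Q)$. Each inner node $Q$ is of one of four types.

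**(I)** *The zone is nonempty on arrival and its leftmost block survives.* No mass leaves the zone. It gains capacity $22\alpha_Q$ and mass $23\alpha_Q$. So $\Phi^+-\Phi^-=-\alpha_Q$.

For the other three types, every block of the old zone expires at $Q$.

**(II)** *$Q$ is not hot.* The new zone is empty, so $\Phi^+-\Phi^-\le0$.

**(III)** *$Q$ is leading and $\theta_Q\le3/4$.* The new zone holds mass $8w_Q$, so $\Phi^+=14w_Q$. Since $\alpha_Q\le w_Q$, we get $\Phi^+-\Phi^-\le15w_Q-\alpha_Q$.

**(IV)** *$Q$ is leading and $\theta_Q>3/4$.* Write $\Phi^+=22w_Q-\sigma_Q+e_Q$. In the difference $22w_Q-\sigma_Q$, the birth contributes $-\alpha_Q$ and the old zone contributes $\Phi^-$. The remaining blocks of the range are cold and contribute at most $22n_Q$. So $\Phi^+-\Phi^-\le22n_Q+e_Q-\alpha_Q$.

Combining these bounds with (15)–(18),
$$\sum_{Q\text{ of type I, III, IV}}\alpha_Q\le(15\cdot552+22\cdot256+1920)\Delta=15832\,\Delta .$$

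At a node of type II we have $\theta_Q<1/4$, so newborn particles with $\xi=1$ are counted in $J_Q$. Since $\xi$ vanishes on initial particles,
$$\mathbb P(\eta=1)\le\Delta+\mathbb P(\xi=1)\le(1+128+23\cdot15832)\Delta\le4\cdot10^5\Delta .$$

This proves Lemma 5, and with it Theorems C, A and B. ∎

## 6. Dyadic expansions of Hörmander kernels

Theorem C has a consequence that involves neither weights nor operator algebras.

**Theorem D.** *Let $K$ be a Banach-space-valued kernel satisfying (H) with $H>0$, and let $\mathcal T$ be a finite forest of cubes as in §3.1. There are functions $c_Q$ on $X\setminus Q^*$, with $c_\omega=K_\omega$ at the leaves, such that for all $\omega\subset P$ in $\mathcal T$,*
$$\sum_{\omega\subset Q\subsetneq P}\ \int_{X\setminus P^*}\|c_Q(x)-c_{\widehat Q}(x)\|\,d\mu(x)\le24\,C_0H. \tag{19}$$

*Proof.* For a family $c$ with $c_\omega=K_\omega$, denote the left side of (19) by $\ell_c(k,\omega)$, where $k=|P|<N$.

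Given positive weights $a$, define $c$ as follows. For $x\notin Q^*$, take the cube $P\in\mathcal W(x)$ containing $Q$. Set $c_Q(x)=z_S(x)$, where $S$ is the last member of $\mathcal F(P)\cup\{P\}$ on the path from $P$ to $Q$. Then $\sum a_k(\omega)\ell_c(k,\omega)$ is exactly the integral in Lemma 1, so it is at most $23C_0H\|a\|$.

The finite vectors that dominate some $\ell_c$ coordinatewise form a convex set in a finite-dimensional space. Suppose it missed the set of vectors with all coordinates below $24C_0H$. Separation would give a nonzero $a\ge0$ with $\sum a\,\ell_c\ge24C_0H\|a\|$ whenever $\ell_c$ is finite. This contradicts the preceding bound applied to the weights $a+\varepsilon$ with $\varepsilon$ small. ∎

Conversely, telescoping (19) bounds $\int_{X\setminus P^*}\|K_\omega-K_{\omega'}\|\,d\mu$ for all leaves $\omega,\omega'\subset P$. So, up to constants, the existence of such expansions at all resolutions is equivalent to the averaged Hörmander condition (2).

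## References

- [BS] J. L. Bentley and J. B. Saxe, *Decomposable searching problems I: static-to-dynamic transformation*, J. Algorithms 1 (1980).
- [C] L. Cadilhac, *Weak boundedness of Calderón–Zygmund operators on noncommutative $L_1$-spaces*, J. Funct. Anal. 274 (2018).
- [CCP] L. Cadilhac, J. M. Conde-Alonso and J. Parcet, *Spectral multipliers in group algebras and noncommutative Calderón–Zygmund theory*, J. Math. Pures Appl. 163 (2022).
- [Ch] M. Christ, *A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral*, Colloq. Math. 60/61 (1990).
- [Cu] I. Cuculescu, *Martingales on von Neumann algebras*, J. Multivariate Anal. 1 (1971).
- [FK] T. Fack and H. Kosaki, *Generalized $s$-numbers of $\tau$-measurable operators*, Pacific J. Math. 123 (1986).
- [HK] T. Hytönen and A. Kairema, *Systems of dyadic cubes in a doubling metric space*, Colloq. Math. 126 (2012).
- [HLW] G. Hong, B. Liao and S. Wang, *Noncommutative maximal ergodic inequalities associated with doubling conditions*, Duke Math. J. 170 (2021).
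- [HLX] G. Hong, X. Lai and B. Xu, *Maximal singular integral operators acting on noncommutative $L_p$-spaces*, Math. Ann. 386 (2023).
- [Hö] L. Hörmander, *Estimates for translation invariant operators in $L^p$ spaces*, Acta Math. 104 (1960).
- [HWWX] G. Hong, L. Wang, X. Wang and B. Xu, *Noncommutative maximal weak type $(1,1)$ estimates for convolution operators under $L_1$-Hörmander conditions*, arXiv:2610.25761.
- [LX] X. Lai and L. Xu, *Noncommutative weak type $(1,1)$ estimates for Calderón–Zygmund operators with a class of $L_1$-integral conditions*, arXiv:2512.06843.
- [M] T. Mei, *Operator valued Hardy spaces*, Mem. Amer. Math. Soc. 188 (2007).
- [P] J. Parcet, *Pseudo-localization of singular integrals and noncommutative Calderón–Zygmund theory*, J. Funct. Anal. 256 (2009).
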